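# Foliations with nef anti-canonical class and small singular locus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a foliation of rank $r$ with nef anti-canonical class on a compact Kähler manifold either is singular in dimension at least $r-1$, or is regular and a direct summand of the tangent bundle. In particular, a conjecture of Druel on foliations with numerically trivial canonical class holds in every codimension. We also give a local criterion for regularity, describe the Fano–Mori contractions in the numerically trivial case, and give an application to Poisson manifolds.

## 1. Introduction

The singular locus $Z(\mathscr G)$ of a foliation $\mathscr G$ can be very small: for a Lefschetz fibration, it is finite. This is not expected to happen when the canonical class $K_{\mathscr G}$ is numerically trivial. The following is proved in [LPT18, Section 5].

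**Theorem (Loray–Pereira–Touzet).** *On a compact Kähler manifold with pseudo-effective canonical class, every foliation with $c_1(\mathscr G)=0$ is regular and has a complementary foliation.*

On uniruled manifolds, singular examples exist. Codimension one is understood by [Tou08] and [LPT18], and codimension two by [Dru17, Theorems 1.1 and 5.2].

**Theorem (Druel).** *Let $\mathscr G$ be a foliation of rank $r$ and codimension $2$ on a projective manifold $X$, with $K_{\mathscr G}\equiv0$ and $\dim Z(\mathscr G)\le r-2$. Then $\mathscr G$ is regular. If $K_X$ is not nef, then $X$ is the blow-up of a compact leaf, or a conic bundle under which $\mathscr G$ projects, or a smooth family of surfaces on which $\mathscr G$ is a flat connection.*

Druel conjectured that the regularity statement holds in any codimension [Dru17, Conjecture 7.5]. Regular foliations of rank two, and those with numerically flat tangent bundle, are studied in [DPPT24]. When $-K_{\mathscr G}$ is only nef, one has the following result [Ou21].

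**Theorem (Ou).** *Let $\mathscr G$ be a foliation with $-K_{\mathscr G}$ nef on a projective manifold. If $\mathscr G$ is regular or has a compact leaf, then it is the pull-back of a foliation with numerically trivial canonical class under a locally trivial fibration.*

In this article, we prove Druel's conjecture, and we extend it to Kähler manifolds and to nef anti-canonical classes. No compact leaf is required.

**Theorem 1.1.** *Let $X$ be a compact Kähler manifold, and let $\mathscr G\subset T_X$ be a foliation of rank $r$. Suppose that $-(K_{\mathscr G}+\Delta)$ is nef for some effective $\mathbb Q$-divisor $\Delta$ with $(X,\Delta)$ klt, for instance $\Delta=0$. If $\dim Z(\mathscr G)\le r-2$, then the following hold.*

1. *The foliation $\mathscr G$ is regular.*
2. *There is a regular foliation $\mathscr E$ with $T_X=\mathscr G\oplus\mathscr E$.*
3. *There is a locally trivial fibration $p\colon X\to Y$ with rationally connected fibers, and a regular foliation $\mathscr G_Y$ with $c_1(\mathscr G_Y)=0$, such that $\mathscr G=p^{-1}\mathscr G_Y$.*

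The bound $r-2$ is optimal, and klt cannot be replaced by log canonical (Example 6.4). The theorem comes from a more precise local criterion. Let $\theta$ be a local holomorphic form defining $\mathscr G$, with no zeros in codimension one.

**Theorem 1.2.** *Let $X$, $\mathscr G$ and $\Delta$ be as above, with no assumption on $Z(\mathscr G)$. Then $\mathscr G$ is regular if and only if $|d\theta|/|\theta|$ is locally bounded on $X$. The points near which this ratio is unbounded form an analytic set, all of whose components have dimension at least $r-1$.*

Next, we extend Druel's description of contractions. For $q=2$, the three kinds of contractions of a smooth surface account for the three cases of his theorem.

**Theorem 1.3.** *Let $\mathscr G$ be a foliation of rank $r$ and codimension $q$ on a projective manifold $X$, with $K_{\mathscr G}\equiv0$ and $\dim Z(\mathscr G)\le r-2$. Analytically locally over $Y$, any Fano–Mori contraction $\phi\colon X\to Y$ has the form*
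$$\mathrm{id}\times\phi_0\colon\mathbb D^r\times X_0\to\mathbb D^r\times Y_0,$$
*where $X_0$ is a manifold of dimension $q$ and $\mathscr G$ is tangent to the polydisc $\mathbb D^r$.*

Finally, let $\tau$ be a Poisson structure on $X$. Its local modular vector fields define a global section of the cokernel of $\tau^\sharp\colon\Omega^1_X\to T_X$. The support $\Sigma$ of this section lies in the degeneracy locus of $\tau$.

**Theorem 1.4.** *Let $(X,\tau)$ be a compact Kähler Poisson manifold of generic rank $r$. If the rank of $\tau$ is not constant, then $\dim\Sigma\ge r-1$.*

In particular, the assumption $r\ge\dim X-2$ in [Dru17, Theorem 1.3] is unnecessary. We do not settle the generalized Bondal conjecture for the lower strata; see [DPPT26] for its status.

**Outline of the paper.** Section 2 recalls the results on foliations that we use. In Section 3, a dimension count shows that the Bott connection is bounded when the singular locus is small. Section 4 excludes certain foliations on rationally connected manifolds, by means of Cartan's classification of primitive Lie algebras. Section 5 treats the numerically trivial case and proves Theorem 1.3. Theorems 1.1 and 1.2 are proved in Section 6, and Theorem 1.4 in Section 7.

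**Notation and global conventions.** Manifolds are connected. An open subset is *big* if its complement is analytic of codimension at least two. Projective bundles parametrize lines. Line bundles are often written additively. A *weight* $u$ on a line bundle stands for the possibly singular metric $e^{-u}$, whose curvature is $dd^cu$.

## 2. Foliations

**2.1 (Foliations).** A foliation on a complex manifold $X$ is a saturated coherent subsheaf $\mathscr G\subset T_X$ stable under the Lie bracket. It is a subbundle exactly outside $Z(\mathscr G)$. Set $K_{\mathscr G}=\det\mathscr G^*$ and $N_{\mathscr G}=\det(T_X/\mathscr G)$, so that $K_X=K_{\mathscr G}-N_{\mathscr G}$. If $q$ is the codimension, the form $\theta$ above is a local generator of $N_{\mathscr G}^*\subset\Omega_X^q$.

**2.2 (Uniruled foliations).** A curve is *tangent* to $\mathscr G$ if it is not contained in $Z(\mathscr G)$ and its general tangent line lies in $\mathscr G$. Suppose that $X$ is compact Kähler. We call $\mathscr G$ *uniruled* if a very general point lies on a rational curve tangent to $\mathscr G$. The cycle space of $X$ has countably many components, all compact. So it is equivalent to ask for a compact irreducible covering family of $1$-cycles whose general member is such a curve.

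The next statement follows by applying [CP19, Theorem 1.1], or its Kähler version ([Ou25], [CaP25, Corollary 1.5]), to a maximal destabilizing subsheaf.

**Theorem 2.3.** *If a foliation $\mathscr G$ on a compact Kähler manifold $X$ is not uniruled, then $K_{\mathscr G}$ is pseudo-effective. If moreover $X$ is projective, then every subsheaf of $\mathscr G$ has non-positive degree for every polarization.*

**Theorem 2.4** ([Dru18, Proposition 8.4]). *Let $\mathscr G$ be a foliation on a projective manifold $X$, and let $H$ be ample. Suppose that there is $c>0$ such that $H^0(X,(S^k\mathscr G)^*\otimes\mathscr O(jH))=0$ whenever $j\ge1$ and $k>cj$. Then $\mathscr G$ is algebraically integrable.*

## 3. Bounded partial connections and applications

**3.1 (Bounded connections).** A *$\mathscr G$-connection* on a line bundle $M$ is a map $\nabla\colon M\to\mathscr G^*\otimes M$ satisfying the Leibniz rule. In a local frame it is given by a section $\eta$ of $\mathscr G^*$. We say that $\nabla$ is *bounded at $x$* if
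$$|\eta(w)|\le C|w|\quad\text{for all }w\in\mathscr G_y\text{ and all }y\notin Z(\mathscr G)\text{ near }x.$$
Here $|w|$ is computed with a hermitian metric on $X$. The condition depends neither on this metric nor on the frame. It passes to subfoliations, and to subfoliations defined on submanifolds not contained in $Z(\mathscr G)$.

The Bott connection on $N^*_{\mathscr G}$ is $\nabla_w\theta=i_wd\theta$. Near a regular point, write $\theta=u\,dz_1\wedge\dots\wedge dz_q$. Then $\eta=(du/u)|_{\mathscr G}$ and $|d\theta|=|\eta|\,|\theta|$. We call $\mathscr G$ *tame* if its Bott connection is bounded at every point.

The dimension count below is of a kind familiar from integral dependence of modules [KT94].

**Lemma 3.2.** *Let $\mathscr G$ have rank $r\ge1$. The points where a $\mathscr G$-connection is unbounded form an analytic subset of $Z(\mathscr G)$, all of whose components have dimension at least $r-1$. In particular, $\mathscr G$ is tame if $\dim Z(\mathscr G)\le r-2$.*

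*Proof.* Set $n=\dim X$. Let $\mathbb G\subset\mathbb P(T_X)$ be the closure of $\mathbb P(\mathscr G|_{X\setminus Z(\mathscr G)})$, and let $\widetilde{\mathbb G}$ be its normalization. It has dimension $n+r-1$, and the fibers of the proper map $\widetilde{\mathbb G}\to X$ have dimension at most $n-1$.

The connection forms are meromorphic sections of $\mathscr O(1)$ on open subsets of $\widetilde{\mathbb G}$, and their differences are holomorphic. By normality and properness, the unbounded locus is the image of their polar set. This polar set has pure dimension $n+r-2$. So the image of each of its components has dimension at least $r-1$. $\square$

For the Bott connection in codimension one, compare the next lemma with [DPPT26, Section 2.2].

**Lemma 3.3.** *Suppose that $M$ has a bounded $\mathscr G$-connection. Consider an irreducible family of compact $1$-cycles whose general member is a curve tangent to $\mathscr G$. Then $M\cdot C=0$ for every component $C$ of every member.*

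*Proof.* We first check that the tangent lines of $C$ belong to $\mathbb G$. Restrict the family to a disc and normalize its total space. The direction of the fibers defines a meromorphic map from this surface to $\mathbb G$. Near a general point of a component mapping onto $C$, the fibration reads $(z_1,z_2)\mapsto z_1^k$. There the map is given by the image of $\partial/\partial z_2$, which proves the claim.

Hence a smooth finite cover $C'$ of $C$ has a map $f\colon C'\to\widetilde{\mathbb G}$ such that the differential of $C'\to X$ factors through $f^*\mathscr O(-1)$. The connection forms are holomorphic on $\widetilde{\mathbb G}$. They therefore give a holomorphic connection on $M|_{C'}$, which must have degree zero. $\square$

A covering family of rational curves is $K_X$-negative. This gives the following.

**Corollary 3.4.** *If $X$ is compact Kähler and $K_X$ has a bounded $\mathscr G$-connection, then $\mathscr G$ is not uniruled.*

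**Proposition 3.5.** *Let $\mathscr G$ be a tame foliation on a compact Kähler manifold $X$. There is an almost holomorphic fibration $p\colon X\dashrightarrow Y$ with rationally connected general fibers such that $\mathscr G=p^{-1}\mathscr G_Y$, where $\mathscr G_Y$ is not uniruled.*

*Proof.* Given finitely many covering families as in 2.2, Campana's quotient is an almost holomorphic fibration $p\colon X\dashrightarrow Y$. Its very general fibers are the equivalence classes for chains of members of these families [Cam81, Cam04]. Choose the families so that $\dim Y$ is minimal.

A very general fiber $F$ is smooth, Kähler and rationally chain connected, hence projective and rationally connected. The components of the members contained in $F$ generate $N_1(F)$ [Kol96, IV.3.13]. By Lemma 3.3, $N_{\mathscr G}|_F$ is numerically trivial, hence trivial.

Thus $\mathscr G$ is defined along $F$ by a section of $\Omega_X^q|_F$. The normal bundle of $F$ is trivial, and $F$ has no holomorphic form of positive degree. So this section lies in $\wedge^qN^*_{F/X}$. It follows that $F$ is tangent to $\mathscr G$, and that $\mathscr G$ is the pull-back of a foliation $\mathscr G_Y$.

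Suppose that a very general point of $Y$ lies on a rational curve tangent to $\mathscr G_Y$. A Kähler resolution of the main component of its preimage has no holomorphic $2$-form. It is therefore projective, and it is rationally connected by [GHS03]. We obtain a covering family of rational curves tangent to $\mathscr G$ and not contracted by $p$. Adding this family lowers $\dim Y$, a contradiction. $\square$

## 4. Foliations with trivial canonical class on rationally connected manifolds

The aim of this section is the following result.

**Proposition 4.1.** *Let $\mathscr G\ne0$ be a foliation with $K_{\mathscr G}\sim0$ on a rationally connected projective manifold $X$. Then $K_X$ has no bounded $\mathscr G$-connection.*

Throughout the section, $X$ is rationally connected and $H$ is a fixed ample divisor. Big open subsets of $X$ are simply connected.

**4.2 (Holonomy).** Let $\mathscr F$ be a stable reflexive sheaf of degree zero. Its holonomy group $R\subset\mathrm{GL}(\mathscr F_x)$ is reductive, and the $R$-invariant subspaces of tensor powers correspond to saturated subsheaves of degree zero. The group is connected in our situation. It is unchanged by restriction to general complete intersections of high degree. See [BK08] for these facts.

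The closed orbits of $R$ in the fibers of $\mathbb P(\mathscr F)$ form a smooth bundle $\mathcal C$ over the locally free locus. Compare the next lemma with [HP19, Theorem 1.1], which deals with sheaves whose symmetric powers are stable.

**Lemma 4.3.** *If $\mathscr F\not\cong\mathscr O_X$, there is $c>0$ such that $H^0(\mathcal C,\mathscr O(k)\otimes\mathscr O(jH))=0$ for $j\ge1$ and $k>cj$.*

*Proof.* There is no such $\mathscr F$ on $\mathbb P^1$, so $\dim X\ge2$. Suppose that the statement fails. Let $S\subset X$ be a very general complete intersection surface of high degree. Then $\mathscr O(1)$ is pseudo-effective on $\mathcal C_S$.

Fix a Kähler form $\omega\in c_1(H|_S)$ and a Hermite–Einstein metric on $\mathscr F|_S$. The closure of its holonomy group is a maximal compact subgroup $K\subset R$. This group acts transitively on the fiber of $\mathcal C_S$.

The curvature of $\mathscr O(1)$ splits into vertical and horizontal parts, $\zeta=\zeta_v+\zeta_h$. The Einstein equation gives $\zeta_h\wedge\omega=0$. If $b$ is the fiber dimension, then
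$$\Psi=\zeta^b\wedge\omega=\zeta_v^b\wedge\omega$$
is closed and semipositive, and $\zeta\wedge\Psi=0$.

Let $u$ be $\zeta$-plurisubharmonic, and set $f=e^u$. This is a bounded quasi-plurisubharmonic function, and $dd^cf\wedge\Psi\ge-f\zeta\wedge\Psi=0$. Hence
$$\int df\wedge d^cf\wedge\Psi=-\int f\,dd^cf\wedge\Psi\le0.$$
So the horizontal derivatives of $f$ vanish. Since $f$ equals its essential upper limit at every point, it is invariant under horizontal flows. The closed set where $f$ is maximal is then all of $\mathcal C_S$.

Thus $u$ is constant and $\zeta_h\ge0$. As $\zeta_h$ is trace-free, it vanishes. Now an element $\xi\in\mathrm{Lie}(K)$ with $\langle\xi e,e\rangle=0$ on the closed orbit is zero, because its extreme eigenvalues are attained on that orbit. So $\mathscr F|_S$ is flat. Since $S$ is simply connected, $R$ is trivial and $\mathscr F\cong\mathscr O_X$, a contradiction. $\square$

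**Lemma 4.4.** *Let $\mathscr S\ne0$ be a non-uniruled foliation on $X$ with $K_{\mathscr S}\sim0$. Suppose that it has no non-zero proper subfoliation of degree zero. Then $H^0(X,\mathscr S)\ne0$, or $\mathscr S$ is algebraically integrable.*

*Proof.* Let $s$ be the rank of $\mathscr S$. By Theorem 2.3, $\mathscr S$ is semistable. Let $U$ be a big open set on which $\mathscr S$ is regular and the quotients of a Jordan–Hölder filtration are locally free.

*Step 1. Reduction of the bundle of formal frames.* Let $D=\mathrm{Aut}\,\mathbb C[[z_1,\dots,z_s]]$, a pro-algebraic group. Let $\mathrm{Fr}\to U$ be the principal $D$-bundle of formal coordinate systems on the leaves. A finite-dimensional representation $V$ of $D$ gives an algebraic vector bundle on $U$, with reflexive extension $\mathscr F_V$. Leafwise jet bundles of the $\mathscr F_V$ are again of this form.

The kernel of $D\to\mathrm{GL}_s$ is pro-unipotent, and tensor products preserve polystability. So $\mathscr F_V$ has a filtration whose graded pieces are polystable of degree zero and locally free on $U$.

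A stable reflexive subsheaf of degree zero in such a sheaf maps isomorphically onto a summand of one graded piece. It is therefore a subbundle over $U$, and the quotient has a filtration of the same kind. By induction, all saturated subsheaves of degree zero are subbundles over $U$. We call them *subobjects*.

The reflexive subquotients of degree zero of the $\mathscr F_V$ thus form a neutral Tannakian category. Restriction to $U$ is an exact tensor functor to vector bundles. By [DM82, Theorems 2.11 and 3.2], there are a closed subgroup $G\subset D$ and a $G$-reduction $Q\subset\mathrm{Fr}$ such that the subobjects of $\mathscr F_V$ correspond exactly to the $G$-invariant subspaces of $V$. The group $G$ is connected, since $U$ is simply connected. It acts on $\mathbb C^s$ with determinant one, since $K_{\mathscr S}\sim0$.

*Step 2. A transitive Lie algebra.* Let $\mathscr F'\subset\mathscr F_V$ be a subobject. In a frame $\varphi\in Q$, its formal sections along the leaf form a submodule $\widehat{\mathscr F}'\subset V[[z]]$. All leafwise jet bundles of $\mathscr F'$ are subobjects too. Hence this submodule does not depend on $\varphi\in Q$.

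Let $\mathfrak l$ be the Lie algebra of formal vector fields on $\mathbb C^s$ whose Lie derivative preserves every $\widehat{\mathscr F}'$. It is closed in the adic topology.

Over a leaf $L$, the tangent space to $\mathrm{Fr}|_L$ at any frame is the space of all formal vector fields. Since the $\widehat{\mathscr F}'$ are constant on $Q$, we have $T_\varphi(Q|_L)\subset\mathfrak l$. Conversely, an element of $\mathfrak l$ vanishing at $0$ preserves all $G$-invariant subspaces. By Chevalley's theorem it belongs to $\mathfrak g=\mathrm{Lie}(G)$. Therefore
$$T_\varphi(Q|_L)=\mathfrak l\quad\text{for all }\varphi\in Q|_L,\qquad\mathfrak l/\mathfrak g=\mathbb C^s.\tag{4.1}$$

We claim that $\mathfrak g$ is a maximal subalgebra of $\mathfrak l$. Let $\mathfrak l'$ be an intermediate subalgebra. Then $V'=\mathfrak l'/\mathfrak g$ defines a subobject $\mathscr S'\subset\mathscr S$. Given $u_1,u_2\in\widehat{\mathscr S}'$, choose $\xi_i\in\mathfrak l'$ with $\xi_i(0)=u_i(0)$. The bracket $[u_1-\xi_1,u_2-\xi_2]$ vanishes at $0$, so
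$$[u_1,u_2](0)=\big([\xi_1,u_2]+[u_1,\xi_2]-[\xi_1,\xi_2]\big)(0)\in V'.$$
This holds in every frame of $Q$. Hence $\mathscr S'$ is a foliation, and it equals $0$ or $\mathscr S$. The claim follows.

*Step 3. The infinite-dimensional case.* We use Cartan's classification of infinite-dimensional closed transitive Lie algebras with maximal isotropy subalgebra [Gui70]. They are the algebra of all formal vector fields, the algebras preserving a volume form or a symplectic form exactly or up to a constant, and the contact algebra.

As the linear isotropy is trace-free, $G$ acts on $\mathbb C^s$ as $\mathrm{SL}_s$ or $\mathrm{Sp}_s$, with $s\ge2$. So $\mathscr S$ is stable and $\mathcal C=\mathbb P(\mathscr S)$. By Lemma 4.3 and Theorem 2.4, $\mathscr S$ is algebraically integrable.

*Step 4. The finite-dimensional case.* By transitivity, $\mathfrak g$ contains no non-zero ideal of $\mathfrak l$. We claim that $\mathfrak l=\mathfrak g\oplus\mathfrak m$ with $\mathfrak m$ a semisimple $\mathfrak g$-module. If $\mathfrak l$ is not semisimple, take for $\mathfrak m$ a minimal abelian ideal. If $\mathfrak l$ is semisimple, the maximal subalgebra $\mathfrak g$ is parabolic or reductive in $\mathfrak l$ [Bou, VIII, §10]. It is not parabolic, because its action on $\mathfrak l/\mathfrak g$ is trace-free. This proves the claim.

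The kernel of the action on $\mathfrak m$ is an ideal of $\mathfrak l$. Thus $G$ is a reductive subgroup of $\mathrm{GL}_s$.

Take an irreducible submodule of $\mathfrak m\cong\mathbb C^s$, with associated stable subsheaf $\mathscr F\subset\mathscr S$. If $\mathscr F\cong\mathscr O_X$, we are done. Otherwise, let $\xi$ be a highest weight vector of this submodule. By (4.1), it defines a vector field on $Q$, which is semi-invariant under the stabilizer of $\mathbb C\xi$. This field descends to a foliation by curves $\mathscr O(-1)\subset T_{\mathcal C|_U}$ lifting the tautological direction in $\mathscr S$.

Let $\overline{\mathcal C}$ be a smooth projective compactification of $\mathcal C|_U$. On $\mathcal C|_U$, an ample line bundle of $\overline{\mathcal C}$ embeds in $\mathscr O(a)\otimes\mathscr O(bH)$ for some $a,b>0$. Suppose that the foliation by curves has pseudo-effective canonical class on $\overline{\mathcal C}$. Then, for every $N$, a power of $\mathscr O(N+a)\otimes\mathscr O(bH)$ has a non-zero section on $\mathcal C|_U$. Such sections extend to $\mathcal C$, which contradicts Lemma 4.3.

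By Theorem 2.3, the general leaves are therefore rational curves. Their images in $X$ show that $\mathscr S$ is uniruled, a contradiction. $\square$

*Proof of Proposition 4.1.* Suppose that $\nabla$ is such a connection. By Corollary 3.4, no subfoliation of $\mathscr G$ is uniruled. By Theorem 2.3, those of degree zero have trivial canonical class. Apply Lemma 4.4 to a non-zero one, $\mathscr S$, of minimal rank $s$.

Suppose first that $\mathscr S$ is algebraically integrable. Let $L$ be the normalization of the closure of a general leaf. The map $\Omega^s_X\to K_{\mathscr S}$ induces a map $\Omega_L^s\to K_{\mathscr S}|_L$, so $K_L+\Delta_L\sim0$ with $\Delta_L\ge0$ [AD13, Section 3]. As $L$ is not uniruled, the Miyaoka–Mori theorem gives $\Delta_L=0$. Thus $K_{\mathscr S}|_L\cong\omega_L$.

As in [EK03], the restriction $H^s(X,\Omega^s_X)\to H^s(L,\omega_L)$ then factors through $H^s(X,K_{\mathscr S})=H^s(X,\mathscr O_X)=0$. This is absurd, since $H^s\cdot L>0$.

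So $\mathscr S$ has a non-zero global section $w$. Let $T$ be the Zariski closure of its flow in the linear algebraic group $\mathrm{Aut}^\circ(X)$. The group $T$ is connected and commutative. It is not unipotent, since the orbits of $w$ would then be rational curves.

Choose $\mathbb G_m\subset T$. By Borel's theorem, its source and its sink contain $T$-fixed points $x_+$ and $x_-$. The characters $\chi_\pm$ of $T$ on the fibers of $K_X$ at these points are distinct, because their weights on $\mathbb G_m$ have opposite signs.

On the other hand, $\mathcal L_w-\nabla_w$ is an endomorphism of $K_X$, hence a constant. Boundedness gives $\eta(w)=0$ at every zero of $w$. So $d\chi_+(w)=d\chi_-(w)$. As the flow of $w$ is Zariski dense in $T$, we get $\chi_+=\chi_-$, a contradiction. $\square$

## 5. Foliations with numerically trivial canonical class

If $\mathscr G$ is tame and $c_1(\mathscr G)=0$, then $K_{\mathscr G}$ is unitary flat, and so $K_X=K_{\mathscr G}-N_{\mathscr G}$ has a bounded $\mathscr G$-connection. Together with Lemma 3.2, the next theorem therefore proves Druel's conjecture. The Hodge-theoretic part of its proof adapts [LPT18, Section 5] and [DPPT24, Section 3].

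**Theorem 5.1.** *Let $\mathscr G$ be a foliation on a compact Kähler manifold $X$. Suppose that $-K_{\mathscr G}$ is pseudo-effective and that $K_X$ has a bounded $\mathscr G$-connection. Then $c_1(\mathscr G)=0$, and $T_X=\mathscr G\oplus\mathscr E$ for some foliation $\mathscr E$. In particular, $\mathscr G$ is regular.*

*Proof.* By Corollary 3.4 and Theorem 2.3, $L=K_{\mathscr G}$ is pseudo-effective. So $c_1(L)=0$, and we give $L$ a flat unitary metric.

Let $\psi\colon X\dashrightarrow B$ be the maximal rationally connected fibration, with $B$ a Kähler manifold of dimension $m$. By [GHS03] and [Ou25], $K_B$ is pseudo-effective.

Let $F$ be a general fiber, and consider the foliation $\mathscr K=\mathscr G|_F\cap T_F$. The quotient $\mathscr G|_F/\mathscr K$ embeds in $N_{F/X}\cong\mathscr O_F^m$, so $-K_{\mathscr K}$ is effective. Moreover, $K_F=K_X|_F$ has a bounded $\mathscr K$-connection. By Corollary 3.4 and Theorem 2.3, $K_{\mathscr K}\sim0$. Proposition 4.1 now gives $\mathscr K=0$.

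Let $M\subset\Omega^m_X$ be the saturation of $\psi^*K_B$. It is a pseudo-effective line bundle, and the inclusion is a section $\beta\in H^0(X,\Omega^m_X\otimes M^*)$. Let $v\in H^0(X,\wedge^rT_X\otimes L)$ define $\mathscr G$. Since $\mathscr K=0$, we have
$$0\ne\sigma:=i_v\beta\in H^0(X,\Omega_X^{m-r}\otimes M^*\otimes L).$$
Let $u$ be a plurisubharmonic weight on $M$. Demailly shows that a holomorphic form with values in the dual of a pseudo-effective line bundle is closed for the singular Chern connection [Dem02, proof of the Main Theorem]. In flat frames of $L$, this reads $\partial(e^u\sigma)=0$.

Let $\omega$ be a Kähler form and $n=\dim X$. Then
$$\Theta=e^u\,\beta\wedge\bar\sigma\wedge\omega^{n-m}$$
is a $\bar\partial$-closed $L^*$-valued $(n,n-r)$-form with bounded coefficients. By the hard Lefschetz theorem, it is cohomologous to $\alpha\wedge\omega^{n-r}$ for some $\alpha\in H^0(X,\Omega^r_X\otimes L^*)$.

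Pair both forms with the $\bar\partial$-closed form $i_v\omega^r$. Up to a constant, this is the conjugate of the metric dual $v^\flat$ of $v$. For $(k,0)$-forms, $\beta_1\wedge\bar\beta_2\wedge\omega^{n-k}$ is a constant multiple of $\langle\beta_1,\beta_2\rangle\omega^n$. Also, $v^\flat\wedge\cdot$ is adjoint to $i_v$. We obtain
$$\int_X\alpha(v)\,\omega^n=c\int_Xe^u|\sigma|^2\omega^n,\qquad c\ne0.$$
So the holomorphic function $\alpha(v)$ is a non-zero constant.

A multiple of $w\mapsto i_{i_w\alpha}v$ is then a projection $T_X\to\mathscr G$. Its kernel $\mathscr E$ is defined by a holomorphic $r$-form with values in the unitary flat bundle $L^*$. Such a form is closed, so $\mathscr E$ is a foliation. $\square$

*Proof of Theorem 1.3.* Write $T_X=\mathscr G\oplus\mathscr E$ as above. Let $f\colon\mathbb P^1\to X$ be contracted by $\phi$. We show that $f$ is tangent to $\mathscr E$.

For $(t,t')$ near the diagonal of $\mathbb P^1\times\mathbb P^1$, let $g(t,t')$ be the intersection of the local $\mathscr E$-leaf through $f(t)$ with the local $\mathscr G$-leaf through $f(t')$. The complement of the diagonal is an affine surface. So $g$ extends to a rational map by the Hartogs–Levi theorem.

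The diagonal and the general rulings avoid the indeterminacy points of $g$. Hence $f_*[\mathbb P^1]\equiv C_{\mathscr G}+C_{\mathscr E}$, where these effective cycles are the images of the rulings and are tangent to $\mathscr G$ and $\mathscr E$ respectively. Then $\phi$ contracts $C_{\mathscr G}$, while $K_X\cdot C_{\mathscr G}=0$ by Lemma 3.3. So $C_{\mathscr G}=0$, which means that $f$ is tangent to $\mathscr E$.

The fibers of $\phi$ are rationally chain connected [HM07] and simply connected [Tak03]. Thus each fiber lies in a leaf of $\mathscr E$, and the holonomy along it is trivial. Near the fiber, $\mathscr E$ is therefore defined by a submersion $h$ to $\mathbb C^r$. The coordinate vector fields lift to commuting sections of $\mathscr G$. These sections and $h$ descend to $Y$, since $\phi_*\mathscr O_X=\mathscr O_Y$. Their flows give the product decomposition. $\square$

## 6. Foliations with nef anti-canonical class

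In this section we prove Theorems 1.1 and 1.2. We follow the direct image method of [CH19], [CCM21] and [Ou21]. For the maximal rationally connected fibration of a Kähler variety, that method is developed in [MWWZ25].

A singular hermitian metric $h$ on a reflexive sheaf has *curvature $\ge\beta$* if $\log|\xi|^2_{h^*}$ is quasi-plurisubharmonic with $dd^c\log|\xi|^2_{h^*}\ge\beta$, for all non-zero local sections $\xi$ of the dual. Such functions extend across analytic sets near which they are bounded above, and always across codimension two. We call the sheaf *almost semipositive* if it has metrics with curvature $\ge-\varepsilon\omega$ for all $\varepsilon>0$, where $\omega$ is a Kähler form.

**Lemma 6.1.** *An almost semipositive reflexive sheaf $\mathscr F$ with $c_1(\mathscr F)=0$ on a compact Kähler manifold is a numerically flat vector bundle.*

*Proof.* For vector bundles this follows from the main theorem of [Wu22]. It remains to show that $\mathscr F$ is locally free. Suppose that it is not free at the center of a coordinate ball $\Omega$, and let $\rho$ be its rank.

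Twist a metric of curvature $\ge-\varepsilon\omega$ by a potential of $\varepsilon\omega$. We get a metric $h$ of semipositive curvature on $\Omega$. Write $\det h=e^{-u}$, with $u\le0$ plurisubharmonic. Choose a hypersurface $D$ such that $\mathscr F$ is trivial on $\Omega\setminus D$, and a point $y\notin D$ with $u(y)>-\infty$.

On $\Omega\setminus D$, approximate $h^*$ by convolution. The corresponding approximations of $h\otimes\det h$ are Nakano semipositive by the Demailly–Skoda theorem. Apply the Ohsawa–Takegoshi theorem on a pseudoconvex exhaustion and pass to the limit. This extends an orthonormal basis of $\mathscr F_y$ to sections $s_i$ with
$$\int|s_i|_h^2e^{-u}\le Ce^{-u(y)},$$
where $C$ is independent of $y$. These sections extend to $\Omega$, because $\mathscr F$ is reflexive and $h$ is locally bounded below in codimension one.

The function $g=\det(s_i)$ vanishes at $0$ and satisfies $|g(y)|^2=e^{u(y)}$. Hadamard's inequality gives $\int|g|^{2/\rho}\le Ce^{-u(y)}$. By the Schwarz lemma,
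$$e^{u(y)}\le C'|y|^2e^{-\rho u(y)}$$
for $y$ near $0$. So the Lelong number of $dd^cu$ at $0$ is bounded below independently of $\varepsilon$. But $dd^cu$ is the restriction of a global positive current of class $\rho\varepsilon[\omega]$, whose Lelong numbers are $O(\varepsilon)$. This is a contradiction. $\square$

**Proposition 6.2.** *Let $X$ be a compact Kähler manifold. Let $\mathscr H$ be the foliation induced by an almost holomorphic fibration $p\colon X\dashrightarrow Y$ with rationally connected general fibers. Let $P$ be a pseudo-effective line bundle which is trivial on general fibers. Suppose that $-(K_{\mathscr H}+P+\Delta)$ is nef, with $(X,\Delta)$ klt. Then $c_1(P)=0$, and $T_X=\mathscr H\oplus\mathscr E_1$ for some foliation $\mathscr E_1$.*

*Proof.* We may assume that the rank $d$ of $\mathscr H$ satisfies $0<d<\dim X$, and that $Y$ is a Kähler manifold. Resolve $p$ by blow-ups $\mu\colon\Gamma\to X$ over its indeterminacy locus, and set $\varphi=p\circ\mu$. Let $X_1$ be the big open set where $p$ is defined and $\mathscr H$ is regular. Let $X_0\to Y_0$ be a smooth proper restriction of $p$. We shrink the Zariski open set $Y_0$ when needed.

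*Step 1. A relative polarization* (compare [ClH24]). Holomorphic $2$-forms on $\Gamma$ come from $Y$. So there is a rational class $c=\omega_\Gamma+\varphi^*b$ such that $b\in H^2(Y,\mathbb R)$ and both $\omega_\Gamma$ and $\mu_*\omega_\Gamma$ are Kähler classes. Let $e\in\mathbb Q$ be the degree of $c^d$ on a general fiber. Then
$$c-\frac{\varphi^*\varphi_*c^{d+1}}{(d+1)e}=\omega_\Gamma-\frac{\varphi^*\varphi_*\omega_\Gamma^{d+1}}{(d+1)e}$$
is rational and of type $(1,1)$. After scaling, it is the class of a $\varphi$-very ample line bundle $A_\Gamma$.

Set $A=(\mu_*A_\Gamma)^{**}$. On $X_1$ it has a smooth weight $a$ with $dd^ca=\omega-p^*\gamma$. Here $\omega$ is a Kähler form on $X$, and $\gamma$ is a closed $(1,1)$-form on $Y$. Subtracting $a$ from a weight that is smooth on $X$, we get a smooth function $\chi$ on $X_1$ with
$$dd^c\chi\ge p^*\gamma-C\omega.$$
The line bundle $L=-K_{\mathscr H}-P$ has weights $\ell_\varepsilon$ with $dd^c\ell_\varepsilon\ge-\varepsilon\omega$, which differ from the canonical weight of $\Delta$ by smooth functions.

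*Step 2. Direct images.* Set $\mathscr W_m=\varphi_*\mathscr O(mA_\Gamma)$, and let $\rho_m$ be its rank. For large $l$, the sheaf $(\mu_*\varphi^*\mathscr W_m)^{**}$ embeds in the reflexive sheaf of $l$-jets of $mA$ along $\mathscr H$. Its saturations there decrease with $l$ and contain a fixed sheaf of the same rank. So they stabilize at a reflexive sheaf $\mathscr F_m$, equal to $p^*\mathscr W_m$ on $X_0$.

In a foliation chart of $X_1$, a section of $\mathscr F_m$ is a meromorphic family $s(x,\cdot)\in H^0(X_{p(x)},mA)$ such that $s(x,y)$ is holomorphic in $(x,y)$, for $y$ near $x$ in the plaque of $x$. In particular, there are multiplication maps $\mathscr F_m\otimes\mathscr F_k\to\mathscr F_{m+k}$.

*Step 3. Bergman kernels.* Let $f\colon V\to Y_0$ be the $j$-fold fiber product of $X_0$. A superscript $(j)$ denotes the sum of the pull-backs from the factors. Let $B$ be a line bundle on $V$ which is globally generated on fibers, and let $\sigma$ be a non-zero section of $B$. Consider the weight
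$$\Phi=N\ell_{1/N}^{(j)}+\log|\sigma|^2+a^{(j)}.$$
It has curvature $\ge-jf^*\gamma$. For $N$ large, $e^{-\Phi/N}$ is locally integrable on general fibers, because $\Delta$ is klt.

On $N(K_{V/Y_0}+L^{(j)})+B+A^{(j)}=B+A^{(j)}-NP^{(j)}$, set
$$u(z)=\sup\Big\{\log|s(z)|^2:\ \int_{V_{f(z)}}|s|^{2/N}e^{-\Phi/N}\le1\Big\},$$
where $s$ runs through the holomorphic sections on the fiber. This weight is bounded below on each general fiber. Apply the plurisubharmonic variation of Bergman kernels ([BP08], [PT18, Section 4]) locally over $Y_0$. It shows that the upper semicontinuous regularization of $u$ has curvature $\ge-jf^*\gamma$. We use this twice.

First take $j=1$ and $B=0$. In a foliation chart of $X_1$, the weight $\Phi$ is bounded above. The mean value inequality on the plaques then bounds $u$ from above. So $u+\chi$ extends to a weight on $A-NP$ with curvature $\ge-C\omega$. Letting $N\to\infty$, we see that $-P$ is pseudo-effective, hence $c_1(P)=0$. From now on we may assume that $P=0$.

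Next take $j=\rho_m$. The determinant $\det(s_i(y_k))$ of a basis of $\mathscr W_m$ defines a non-zero section of $mA^{(j)}-f^*\det\mathscr W_m$. Let $\sigma$ be its $\nu$-th power. Restricting $u$ to the diagonal, we get a weight $u_\nu$ on
$$\rho_m(\nu m+1)A-\nu\det\mathscr F_m$$
over $X_0$, with curvature $\ge-\rho_mp^*\gamma$.

Near a point of $X_1$ where $\mathscr F_m$ is free, use a basis $s_i(x,\cdot)$ of $\mathscr F_m$. By Step 2, the determinant is uniformly bounded on products of small plaques. The mean value inequality again shows that $u_\nu$ is locally bounded above.

*Step 4. Numerical flatness.* Fix $k\ge1$, and set
$$\delta=\frac k{\nu m+2},\qquad t=\frac{\nu\delta}{\rho_m},\qquad w=\delta\Big(\frac{u_\nu}{\rho_m}+a\Big).$$
Then $w$ is a weight on $kA-t\det\mathscr F_m$, and $dd^c(\ell_\delta+w)\ge-2\delta p^*\gamma$. Since $K_{\mathscr H}+L=0$, the formula
$$\|s\|^2=\int_{X_y}|s|^2e^{-\ell_\delta-w}$$
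defines a metric on the twist of $\mathscr W_k$ by $-t\det\mathscr W_m$. Its curvature is $\ge-2\delta\gamma$ by positivity of direct images [PT18, Section 3].

Pull this metric back to $X_0$. In codimension one on $X$, the weight $\ell_\delta+w$ is bounded above and $\mathscr F_k$ is a subbundle of a jet bundle. By Cauchy's estimates, the metric is locally bounded below there.

Multiply it by $e^{-2\delta\chi}$, and correct $t$ to its limit $k/(m\rho_m)$ using a fixed smooth metric on $\det\mathscr F_m$. The result extends to $X$, with curvature $\ge-O(1/\nu)\,\omega$. So the twist of $\mathscr F_k$ by $-\frac{k}{m\rho_m}\det\mathscr F_m$ is almost semipositive.

Taking determinants and exchanging $k$ and $m$, we find that $c_1(\mathscr F_m)/(m\rho_m)$ does not depend on $m$. By Lemma 6.1, the sheaves
$$\mathscr V_j=\mathscr F_{j\rho_1}\otimes(\det\mathscr F_1)^{-j}$$
are numerically flat vector bundles.

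*Step 5. The splitting.* Numerically flat bundles are successive extensions of unitary flat bundles [DPS94, Theorem 1.18]. They carry canonical flat connections, compatible with tensor products and with all morphisms [Sim92, Section 3]. The kernels of $S^j\mathscr V_1\to\mathscr V_j$ are therefore parallel. They define a flat fiber bundle $\mathcal X\subset\mathbb P(\mathscr V_1^*)$ over $X$, whose fiber is a general fiber $F$ of $p$.

Evaluation gives a section of $\mathcal X$ over $X_1$. In a local flat frame $(s_i)$ of $\mathscr V_1$, it is the map $g(y)=[s_i(y,y)]\in F$.

On a general fiber of $p$, the bundle $\mathscr V_1$ is trivial and has only one holomorphic connection. Hence $[s_i(x,y)]$ does not depend on $x$ in the plaque of $y$. This holds on $X_0$, and by continuity on $X_1$. Since $A_\Gamma$ is $\varphi$-very ample, $\mathscr F_{\rho_1}$ generates $1$-jets along every plaque in $X_1$. So $g$ is a local biholomorphism on each plaque.

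The fibers of the maps $g$ thus form a foliation complementary to $\mathscr H$ on $X_1$. The resulting projection $T_X\to\mathscr H$ extends to $X$ by reflexivity. $\square$

Theorems 1.1 and 1.2 follow from Lemma 3.2 and the next result.

**Theorem 6.3.** *Let $\mathscr G$ be a tame foliation on a compact Kähler manifold $X$. Suppose that $-(K_{\mathscr G}+\Delta)$ is nef, with $(X,\Delta)$ klt. Then conclusions (1)–(3) of Theorem 1.1 hold.*

*Proof.* Let $p\colon X\dashrightarrow Y$ and $\mathscr G_Y$ be given by Proposition 3.5, and let $\mathscr H$ be the foliation induced by $p$. By flattening, we may assume that $Y$ is a Kähler manifold and that no divisor of $X$ maps into codimension two.

On a big open set, $dp$ induces a generic isomorphism $\mathscr G/\mathscr H\to p^*\mathscr G_Y$. So $P=K_{\mathscr G}-K_{\mathscr H}$ is the sum of $p^*K_{\mathscr G_Y}$ and an effective vertical divisor. It is trivial on general fibers, and pseudo-effective by Theorem 2.3. Proposition 6.2 gives $c_1(P)=0$ and $T_X=\mathscr H\oplus\mathscr E_1$.

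Now $\mathscr H$ is regular and has a simply connected compact leaf. By [Per01], all its leaves are compact with finite holonomy. The holonomy cover of a leaf is a deformation of the general leaf, so it has $\chi(\mathscr O)=1$. The holonomy is therefore trivial.

We may thus take for $p$ a submersion onto the leaf space, which is Kähler by fiber integration. The foliation $\mathscr E_1$ makes $p$ locally trivial.

On this new base, $p^*K_{\mathscr G_Y}=P$, so $c_1(\mathscr G_Y)=0$. The foliation $\mathscr G_Y$ is tame, since its defining forms pull back to those of $\mathscr G$. Theorem 5.1 gives $T_Y=\mathscr G_Y\oplus\mathscr E_Y$. Hence $\mathscr G$ is regular, with complement $\mathscr E=\mathscr E_1\cap p^{-1}\mathscr E_Y$. $\square$

**Example 6.4.** (a) Let $B$ be a complex torus of dimension $r-1$. On $\mathbb P^{q+1}\times B$, with $q\ge1$, consider the foliation spanned by $T_B$ and a general diagonal vector field. Its canonical class is trivial, and its singular locus has dimension $r-1$.

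(b) Blow up the base curve of a general pencil of quadrics in $\mathbb P^3$, with exceptional divisor $E$. The fibration over $\mathbb P^1$ defines a foliation of rank $2$ with four singular points. Here $K_{\mathscr G}+E\sim0$, and $(X,E)$ is log canonical.

## 7. Poisson manifolds

**7.1 (Modular vector fields).** For a local volume form $\Omega$, the modular vector field $\zeta$ of $\tau$ is defined by $\mathcal L_{\tau^\sharp df}\,\Omega=\zeta(f)\,\Omega$. Replacing $\Omega$ by $u\Omega$ adds $(\tau^\sharp df)(u)/u$ to $\zeta(f)$. So the class of $\zeta$ in $\operatorname{coker}\tau^\sharp$ is globally defined. Darboux coordinates show that this class vanishes where $\tau$ has maximal rank.

*Proof of Theorem 1.4.* Suppose that $\dim\Sigma\le r-2$. Let $\mathscr G$ be the saturation of the image of $\tau^\sharp$. Then $\tau^{r/2}$ is a non-zero section of $-K_{\mathscr G}$.

Away from $\Sigma$, write locally $\zeta=\tau^\sharp\lambda$ with $\lambda$ a holomorphic $1$-form, and set $\eta=-\lambda|_{\mathscr G}$. Then $\eta(\tau^\sharp df)=\zeta(f)$. So $\eta$ does not depend on $\lambda$, and it changes by $du/u$ when $\Omega$ is replaced by $u\Omega$.

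These forms define a bounded $\mathscr G$-connection on $K_X$ over $X\setminus\Sigma$. It extends to $X$ by reflexivity, and it is bounded everywhere by Lemma 3.2. By Theorem 5.1, $\mathscr G$ is regular and $c_1(\mathscr G)=0$. Hence $\tau^{r/2}$ vanishes nowhere, and $\tau$ has constant rank. $\square$
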